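# Non-nef loci and restricted base loci on normal excellent schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ein, Lazarsfeld, Mustață, Nakamaye and Popa proved that asymptotic orders of vanishing detect the restricted base locus of a big divisor on a smooth complex projective variety. We prove this, in a form uniform in the valuation, for every normal scheme projective over an excellent base. There is no further hypothesis on singularities or characteristic. This proves Iwane's relative form of the Boucksom–Broustet–Pacienza conjecture. The main step is a uniform approximation theorem for divisorial filtrations of excellent normal domains.

## 1. Introduction

Let $X\to S$ be a projective surjective morphism of integral excellent Noetherian schemes, with $X$ normal. Divisors are $\mathbf R$-Cartier, and positivity is relative to $S$. For a Cartier divisor $D$, let $\mathfrak b|D|$ be its relative base ideal. A *valuation on $X$* is a real valuation $v$ of the function field with a center $c(v)\in X$. For $\mathbf Q$-Cartier $D$, put
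$$v(\|D\|)=\inf_m \frac{v(\mathfrak b|mD|)}m,\qquad \mathbf B(D)=\bigcap_m V(\mathfrak b|mD|).$$
For arbitrary $D$, put
$$v_{\rm num}(D)=\sup_A v(\|D+A\|),\qquad \mathbf B_-(D)=\bigcup_A\mathbf B(D+A),$$
where $A$ runs over ample divisors such that $D+A$ is $\mathbf Q$-Cartier. On the big cone of a complex projective variety, $v_{\rm num}$ is the continuous function of [ELMNP, Theorem A].

The *non-nef locus* $\operatorname{NNef}(D)$ is the union of the closures of the centers of the divisorial valuations with $v_{\rm num}(D)>0$. By convention it is $X$ if $D$ is not pseudoeffective.

### Previous results

Theorem B of [ELMNP] says that, for $X$ smooth over $\mathbf C$ and $D$ big, $v_{\rm num}(D)>0$ if and only if $c(v)\in\mathbf B_-(D)$; see also Nakayama [Na]. Boucksom, Broustet and Pacienza conjectured that $\operatorname{NNef}(D)=\mathbf B_-(D)$ on every normal projective variety [BBP, Conjecture 2.7]. Iwane conjectured the same for every $X\to S$ as above [Iw, Conjecture 1.2]. The equality has been proved in these cases:

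- varieties of klt type in characteristic zero (Cacciola–Di Biagio [CdB]);
- smooth, and then strongly $F$-regular, varieties in characteristic $p$ (Mustață [Mus], Sato [Sa], Murayama [Mur]);
- adjoint divisors of NQC log canonical generalized pairs (Tsakanikas–Xie [TX]);
- regular $X$ over a complete local base of mixed characteristic (Hacon–Lamarche–Schwede [HLS]);
- $\dim X\le2$, relative versions of the klt and strongly $F$-regular cases, and klt or BCM-regular type singularities over Dedekind schemes of characteristic zero (Iwane [Iw]).

A closely related problem is the envelope conjecture of Boucksom–Jonsson [BJ]. Wu [Wu] recently proved it over trivially or discretely valued fields of equal characteristic zero. Fang, Han and Xia [FHX] proved it over algebraically closed trivially valued fields of any characteristic.

### Results

**Theorem A.** *Let $D$ be a divisor on $X$, and let $A$ be ample with $D+A$ $\mathbf Q$-Cartier. There is an integer $m\geq1$ such that $m(D+A)$ is Cartier and*
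$$v\big(\mathfrak b|m(D+A)|\big)\le m\,v_{\rm num}(D)\qquad\text{for every valuation $v$ on $X$.}$$

**Theorem B.** *For every divisor $D$ on $X$, one has $\operatorname{NNef}(D)=\mathbf B_-(D)$. More precisely, for every valuation $v$ on $X$,*
$$v_{\rm num}(D)>0\iff c(v)\in \mathbf B_-(D).$$

When $S$ is the spectrum of an algebraically closed field, these statements can also be deduced from the envelope property in [FHX], so I claim only a different proof in that case. What is new is that they hold over every excellent base, for arbitrary normal singularities. In particular, Theorem B proves Iwane's conjecture in full. For example, it applies to every normal integral projective scheme over $\mathbf Z$, and to every normal projective modification of a complete local domain.

Both theorems follow from a result in commutative algebra. A *semivaluation* on a ring $R$ is a map $y:R\to[0,\infty]$ with $y(0)=\infty$, $y(1)=0$, $y(fg)=y(f)+y(g)$ and $y(f+g)\ge\min\{y(f),y(g)\}$. Its value on an ideal is its minimum on that ideal.

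**Theorem C.** *Let $R$ be an excellent normal domain. Let $v_1,\dots,v_r$ be divisorial valuations over $R$, let $c_1,\dots,c_r\ge0$ be real numbers, and put*
$$\mathfrak a_k=\{f\in R: v_i(f)\ge kc_i\text{ for all }i\}.$$
*Let $\mathfrak q\neq0$ be an ideal with $v_i(\mathfrak q)>0$ for all $i$. For every $\delta>0$ there is $k\ge1$ such that*
$$\frac{y(\mathfrak a_k)}k\le \frac{y(\mathfrak a_l)}l+\delta\,y(\mathfrak q)$$
*for all $l\ge1$ and all semivaluations $y$ on $R$.*

We also obtain the continuity of envelopes of model metrics (cf. [BFJ]) over any complete discretely valued field. In equal characteristic zero this is due to [BFJ] for smooth varieties and to [Wu] in general.

**Corollary D.** *Let $S$ be the spectrum of a complete discrete valuation ring with fraction field $K$. Let $D$ be a Cartier divisor on $X$ that is ample on $X_K$. Then $y\mapsto\inf_m y(\mathfrak b|mD|)/m$ is continuous on the Berkovich space $X_K^{\rm an}$.*

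### Method

Theorem C amounts to the continuity of $\sigma(y)=\lim y(\mathfrak a_k)/k$. We reduce to a Galois cover of a complete regular local ring. Subadditivity of multiplier and test ideals gives continuity off the ramification locus (§3), in the spirit of [ELS] and [Ta]. We then induct on the order of the inertia group, by averaging over that group and applying a maximum principle (§5).

Norms along finite projections and maximum principles also appear in [Wu] and [FHX]. The proof in [FHX] uses a smooth projective alteration, and no regular analogue is known over a general excellent base. Here the necessary comparison of conjugate valuations (§4) uses only resolution in dimension two.

## 2. Preliminaries

A *divisorial valuation* over an excellent domain $R$ is a positive multiple of the valuation of a DVR $W$, with $R\subset W\subset\operatorname{Frac}R$, that is essentially of finite type over $R$. Its extensions to a finite field extension are divisorial over the integral closure of $R$. We use three standard facts.

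**(F1)** *Let $R_0$ be an excellent domain and $W\supset R_0$ a DVR essentially of finite type over $R_0$, with nonzero center $\mathfrak p$. Then $V=W\cap\operatorname{Frac}R_0$ is a DVR essentially of finite type over $R_0$.*

Indeed, $\operatorname{trdeg}_{\kappa(V)}\kappa(W)\le\operatorname{trdeg}_{R_0}W$, so the dimension formula gives $\operatorname{trdeg}_{\kappa(\mathfrak p)}\kappa(V)\ge\operatorname{ht}\mathfrak p-1$. Adjoin to $R_0$ that many elements of $V$ with algebraically independent residues, and normalize. The center of $V$ then has height one.

**(F2)** *Let a finite group $H$ act on a ring $R$, let $\mathfrak b$ be an $H$-stable ideal, and let $y$ be a semivaluation. There are $1\le i\le |H|$ and $s\in\mathfrak b^i\cap R^H$ with $y(s)\le i\,y(\mathfrak b)$.*

Take $x\in\mathfrak b$ with $y(x)=y(\mathfrak b)$. Since $x$ is a root of $\prod_h(T-hx)$, one of the coefficients of this polynomial works.

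**(F3)** *Let $\nu$ be a divisorial valuation centered at the maximal ideal $\mathfrak n$ of an excellent normal local domain. For every $N$ there is $N'$ with $\{f:\nu(f)\ge N'\}\subset\mathfrak n^N$.*

This is a weak form of the Izumi–Rees theorem [Re], [HS].

### The space of semivaluations

Until the end of §5, fix the data of Theorem C. The case $r=0$ is trivial, so assume $\mathfrak q\ne R$. Let
$$\mathcal V=\{y:\ y(\mathfrak q)=1\},$$
with the topology of pointwise convergence. This space is compact Hausdorff. Rescale the pairs $(v_i,c_i)$ so that $v_i\in\mathcal V$.

Call an ideal *open* if it contains a power of $\mathfrak q$. Each $\mathfrak a_k$ is open. Put
$$u_k(y)=y(\mathfrak a_k)/k,\qquad \sigma=\inf_k u_k=\lim_k u_k .$$
The functions $u_k$ are continuous, and $u_{kl}\le u_k$. So $u_{n!}$ decreases to $\sigma$, which is nonnegative, bounded and upper semicontinuous. Let
$$\sigma_*(y)=\sup_{U\ni y}\ \inf_U\sigma$$
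be its lower semicontinuous regularization, where $U$ runs over neighborhoods of $y$.

By Dini's theorem, **Theorem C is equivalent to the continuity of $\sigma$**. Indeed, a semivaluation with $0<y(\mathfrak q)<\infty$ can be rescaled into $\mathcal V$. The inequality is trivial if $y(\mathfrak q)=\infty$, and $y(\mathfrak a_k)=0$ if $y(\mathfrak q)=0$.

A *model* is the normalized blow-up $Y$ of an open ideal, such that $\mathfrak q\mathcal O_Y$ is invertible. A divisor on $Y$ is *vertical* if it is supported on $V(\mathfrak q\mathcal O_Y)$. The map $Y\to\operatorname{Spec}R$ is proper and is an isomorphism off $V(\mathfrak q)$. Hence each $y\in\mathcal V$ has a center in $V(\mathfrak q\mathcal O_Y)$ and a finite value $y(\Theta)$ on each vertical $\mathbf Q$-Cartier divisor $\Theta$. Every point of $V(\mathfrak q\mathcal O_Y)$ is such a center.

We call $\theta(y)=y(\Theta)$ a *PL function determined on $Y$*. The PL functions are the $\mathbf Q$-linear combinations of the functions $y(\mathfrak b)$ with $\mathfrak b$ open. The *vertices* of $Y$ are the finitely many points of $\mathcal V$ given by its vertical prime divisors.

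**Lemma 2.1.** *PL functions are dense in $C^0(\mathcal V)$. If $\theta$ is determined on $Y$, then:*

1. *if $f\in R$, $k\in\mathbf N$ and $w(f)\ge k\theta(w)$ at every vertex $w$, then $y(f)\ge k\theta(y)$ on $\mathcal V$;*
2. *$\sigma-\theta$ attains its infimum at a vertex.*

*Proof.* PL functions form a $\mathbf Q$-vector space that contains $1$ and is stable under minima. The functions $y((f)+\mathfrak q^N)$ separate points. Density follows from the lattice form of the Stone–Weierstrass theorem.

In (1), the divisor $\operatorname{div}f-k\Theta$ is effective on the normal scheme $Y$. For (2), apply (1) to all $f\in\mathfrak a_k$ and to $\theta+c$, where $c$ is any rational number below the minimum of $\sigma-\theta$ on the vertices. ∎

The next lemma is an algebraic analogue of Rossi's local maximum principle.

**Lemma 2.2.** *Let $J$ be an ideal and $t\ge1$ an integer with $v_i(J)\le t$ for all $i$. Let $f\in R$ and $m\geq 1$. Suppose that $y(f)/m>\sigma(y)$ for all $y\in\mathcal V$ with $t\le y(J)\le t+1$. Then $y(f)/m\ge\sigma(y)$ for all $y\in\mathcal V$ with $y(J)\ge t+1$.*

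*Proof.* The shell $\{t\le y(J)\le t+1\}$ is compact, and $u_{n!}$ decreases to $\sigma$. After replacing $(f,m)$ by a suitable $(f^l,ml)$, we may therefore assume that $y(f)>y(\mathfrak a_m)$ on the shell.

On a suitable model $Y$ there are effective vertical Cartier divisors $E,E',\Gamma_1,\Gamma_2$ with
$$\mathfrak a_m\mathcal O_Y=\mathcal O(-E),\qquad(\mathfrak a_m+(f))\mathcal O_Y=\mathcal O(-E'),$$
$$y(\Gamma_1)=t+1-y(J+\mathfrak q^{t+1}),\qquad y(\Gamma_2)=y(J+\mathfrak q^{t+1})-y(J+\mathfrak q^t).$$
The center of $y$ lies on $\Gamma_1$ exactly when $y(J)<t+1$, and on $\Gamma_2$ exactly when $y(J)>t$. Hence the support of the effective divisor $\Delta=E-E'$ lies in $\Gamma_1\cup\Gamma_2$ and misses $\Gamma_1\cap\Gamma_2$. So $\Delta=\Delta_1+\Delta_2$, where the $\Delta_i$ are effective Cartier divisors with the disjoint supports $\operatorname{Supp}\Delta\cap\Gamma_i$.

The divisor $-E+\Delta_2$ is nef over $R$. Indeed, $-E$ and $-E'$ are globally generated. On a curve in a fiber that is not contained in $\Delta_2$, its degree is at least that of $-E$. On a curve contained in $\Delta_2$, its degree equals that of $-E'$.

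Choose an effective vertical Cartier divisor $N$ with $-N$ ample, and a rational $\varepsilon>0$. By Kleiman's theorem on the fibers, $-(E-\Delta_2+\varepsilon N)$ is ample. For sufficiently divisible $n$, the sheaf $\mathcal O(-n(E-\Delta_2+\varepsilon N))$ is generated by its sections, which form an ideal $\mathfrak c\subset R$.

Since $v_i(\Delta_2)=0$ for all $i$, we have $\mathfrak c\subset\mathfrak a_{mn}$. If $y(J)\ge t+1$, then $y(\Delta_1)=0$, so
$$m\sigma(y)\le y(\mathfrak c)/n=y(E')+\varepsilon y(N)\le y(f)+\varepsilon y(N).$$
Let $\varepsilon\to0$. ∎

## 3. A subadditivity estimate

Let $Q\subset W$ be a generically étale extension of regular domains, essentially of finite type. Its Jacobian ideal $J_{W/Q}=\operatorname{Fitt}_0\Omega_{W/Q}$ is invertible and is multiplicative in towers [LS]. If $W$ is a DVR birational to $Q$, then $\operatorname{ord}_WJ_{W/Q}$ is the corresponding coefficient of the relative canonical divisor.

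The following known result is the deepest input to our proof.

**Theorem 3.1.** *Let $Q$ be a complete regular local ring. There are arbitrarily large integers $l$ with the following property. For every $0\ne f\in Q$ there is an ideal $\mathfrak b$ such that $f\in\mathfrak b^l$ and*
$$\operatorname{ord}_W\mathfrak b\ \ge\ \tfrac1l\operatorname{ord}_Wf-1-\operatorname{ord}_WJ_{W/Q}$$
*for every divisorial valuation ring $W$ over $Q$.*

*References.* It suffices to find $\mathfrak b$ with $f\in\mathfrak b^l$ and $\mathfrak b\subset H^0(Y,\omega_Y(-Z))$ for every normal projective birational $Y\to\operatorname{Spec}Q$, where $Z=\lfloor\frac1l\operatorname{div}_Yf\rfloor$.

In equal characteristic zero, take the multiplier ideal of $f^{1/l}$ and use subadditivity [DEL], [JM, Appendix A].

In mixed characteristic, take the perfectoid test ideal of $f^{1/l}$ of Ma and Schwede [MS]. They prove $f\in\tau(f)\subset\tau(f^{1/l})^l$ (properties (C) and (E) in their introduction). The required containment is the comparison theorem stated in the same introduction.

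In characteristic $p$, take $l=p^e$. The following is the usual test ideal argument (cf. [HY]), and it does not need $F$-finiteness. Let $E=H^{\dim Q}_{\mathfrak m}(Q)$, let $N=\ker(fF^e:E\to E)$, and put $\mathfrak b=\operatorname{Ann}N$. By Matlis duality and flatness of Frobenius, $F^e(N)$ generates $\operatorname{Ann}_E\mathfrak b^{[l]}$. Hence $f\in\mathfrak b^{[l]}\subset\mathfrak b^l$.

The map $fF^e:\mathcal O_Y\to F^e_*\mathcal O_Y$ factors through $\mathcal O_Y(Z)$. Also $E\to H^{\dim Q}_{\mathfrak m}R\Gamma(Y,\mathcal O_Y)$ is injective, since regular rings are pseudo-rational [LT]. So $N$ contains the kernel of $E\to H^{\dim Q}_{\mathfrak m}R\Gamma(Y,\mathcal O_Y(Z))$. By duality, this kernel has annihilator $H^0(Y,\omega_Y(-Z))$. ∎

**Proposition 3.2.** *Suppose that $R$ is the integral closure of a complete regular local ring $\Lambda$ in a finite separable field extension. Let $z\in\mathfrak m_R$ be a primitive element, with minimal polynomial $F\in\Lambda[T]$. There is a constant $C$ such that, for all integers $L,m\ge1$ and all $y\in\mathcal V$,*
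$$y(\mathfrak a_m)\le m\sigma(y)+L\,y(F'(z))+C\Big(\frac mL+1\Big).\tag{1}$$
*In particular, $\sigma$ is continuous on the open set $\{y(F'(z))<\infty\}$.*

*Proof.* Put $Q=\Lambda[[T]]$ and $F_1=F/(T-z)\in R[T]$. Take $l$ as in Theorem 3.1, put $n=Ll$, and let $0\ne f\in\mathfrak a_{ml}$. Taking field traces of the coefficients, define
$$\tilde f=\operatorname{Tr}(fF_1^n)\in\Lambda[T].$$
Every conjugate of $F_1$ other than $F_1$ itself is divisible by $T-z$. Hence
$$\tilde f-fF_1^n\in(T-z)^nR[T],\qquad \tilde f(z)=fF'(z)^n\neq0.\tag{2}$$
Apply Theorem 3.1 to $\tilde f$ to get an ideal $\mathfrak b\subset Q$. Let $\mathfrak c\subset R$ be the ideal generated by its image under $T\mapsto z$. Then
$$fF'(z)^{Ll}\in\mathfrak c^l.\tag{3}$$

We bound $v_i(\mathfrak c)$ from below. Let $V$ be the valuation ring of $v_i$, with uniformizer $a$ and integer valuation $\operatorname{ord}$. Put $\mu=\operatorname{ord}\mathfrak q$, so that $v_i=\operatorname{ord}/\mu$.

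Let $O$ be the localization of $V\otimes_\Lambda Q=V\otimes_RR[[T]]$ at $(a,T-z)$. It is a regular local ring of dimension two with $O/(T-z)=V$. It is essentially of finite type and generically étale over $Q$, of generic degree $\deg F$. Moreover $J_{O/Q}=J_{V/\Lambda}O$.

Put $s=\lfloor m\mu c_i/L\rfloor+1$. Let $w$ be the monomial valuation on $O$ with $w(a)=1$ and $w(T-z)=s$. Its valuation ring is $W=O[(T-z)/a^s]_{(a)}$, and $J_{W/O}=(a^s)$. By (F1), $W_0=W\cap\operatorname{Frac}Q$ is divisorial over $Q$. The ramification index of $W/W_0$ is at most $\deg F$, and multiplicativity gives
$$w(J_{W_0/Q})\le w(J_{W/Q})=s+\operatorname{ord}J_{V/\Lambda}.$$
By (2), $w(\tilde f)\ge\min\{\operatorname{ord}f,\,ns\}\ge ml\mu c_i$. Theorem 3.1, applied to $W_0$, now gives
$$\operatorname{ord}\mathfrak c\ \ge\ w(\mathfrak b)\ \ge\ m\mu c_i-\deg F-s-\operatorname{ord}J_{V/\Lambda}.$$

Thus $v_i(\mathfrak c)\ge mc_i-C_0(m/L+1)$ for all $i$, with $C_0$ independent of $f,l,L,m$. So $\mathfrak q^N\mathfrak c\subset\mathfrak a_m$ for $N=\lceil C_0(m/L+1)\rceil$. By (3),
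$$y(\mathfrak a_m)\le N+y(f)/l+L\,y(F'(z)).$$
Minimize over $f$ and let $l\to\infty$ to obtain (1).

Taking first $L$ and then $m$ large in (1), we see that $u_m\to\sigma$ uniformly wherever $y(F'(z))$ is bounded. This gives the last assertion. ∎

## 4. Conjugate valuations

In this section, $R$ is the integral closure of a complete regular local ring $\Lambda$ in a finite Galois extension with group $G$.

For $g\in G$, let $I_g$ be the ideal generated by all $gx-x$ with $x\in R$. Note that $I_{gg'}\subset I_g+I_{g'}$. For a subgroup $H$, put $I_H=\sum_{h\in H}I_h$. The *inertia group* of $y\in\mathcal V$ is
$$H(y)=\{g\in G: y(I_g)=\infty\}.$$
For any ideal $\mathfrak c$ and any $h\in H$,
$$y(\mathfrak c)<y(I_H)\ \Longrightarrow\ (y\circ h)(\mathfrak c)=y(\mathfrak c).\tag{4}$$
The ideal $I_H$ is $H$-stable. So $H$ acts on the open set
$$\mathcal T_H=\{y\in\mathcal V:y(I_H)>1\},$$
although $\mathfrak q$ need not be $H$-stable.

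**Proposition 4.1.** *Let $y_0\in\mathcal V$ have inertia group $H\ne1$, and put $\alpha=\sigma_*(y_0)$. Every open neighborhood $U\subset\mathcal T_H$ of $y_0$ contains a point $y$ with $\sigma(y\circ h)\le\alpha$ for all $h\in H$.*

*Proof.* Write $I=I_H$. This ideal is nonzero.

**Step 1: a ray of monomial valuations.** We construct a two-dimensional regular local ring $O$, birational and essentially of finite type over $R$, with parameters $a,e$ such that
$$\mathfrak qO=a^\mu O\quad(\mu\geq1),\qquad I\subset eO.$$
For $s>0$, let $\nu_s\in\mathcal V$ be the monomial valuation with $\nu_s(a)=1/\mu$ and $\nu_s(e)=s$. The construction will also give
$$\sigma(\nu_s)\le\alpha\ \text{ for all }s>0,\qquad \nu_s\in U\ \text{ for some arbitrarily large }s.\tag{5}$$

By Lemma 2.1 there is a PL function that is positive at $y_0$ and less than $-\alpha$ off $U$. Let $\theta$ be its minimum with $0$, determined on a model $Y$. For integers $t\ge1$, put
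$$\theta_t(y)=\theta(y)+y(I+\mathfrak q^t)-t .$$
Since $\theta_t(y_0)=0$, we have $\inf(\sigma-\theta_t)\le\alpha$. By Lemma 2.1, the infimum is attained at a vertex $w_t$ of the normalized blow-up of $Y$ along $I+\mathfrak q^t$. The three functions $\sigma$, $-\theta$ and $t-y(I+\mathfrak q^t)$ are nonnegative. Hence
$$\sigma(w_t)\le\alpha,\qquad w_t\in U,\qquad w_t(I)\ge t-\alpha.\tag{6}$$

Let $Y'$ be the normalized blow-up of $Y$ along $I$, and let $\Gamma$ be the reduced divisor underlying $V(I\mathfrak q\,\mathcal O_{Y'})$. By excellence, the set $\Xi$ of codimension-two points at which $Y'$ or $\Gamma$ is not regular is finite.

Since $w_t(I)\to\infty$, the valuation $w_t$ is not a divisor on $Y'$ for large $t$. It is a divisor on the normalized blow-up of $(I+\mathfrak q^t)\mathcal O_{Y'}$. This ideal is locally generated by two elements, so the blow-up has fibers of dimension at most one. By the dimension formula, the center of $w_t$ on $Y'$ has codimension two. The center lies in $\Xi$, because at every other codimension-two point the ideal is principal.

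Pass to a subsequence with a fixed center $\xi\in\Xi$. By resolution for excellent surfaces [Li], there is a resolution of $\operatorname{Spec}\mathcal O_{Y',\xi}$ on which the preimage of $\Gamma$ has simple normal crossings. For large $t$, the center of $w_t$ on this resolution is again a closed point at which $I+\mathfrak q^t$ is not principal. It is therefore one of the finitely many crossing points.

Pass to a subsequence with a fixed crossing point. Let $O$ be its local ring, and let $a,e$ be equations of the two branches. Both $IO$ and $\mathfrak qO$ are generated by monomials. Thus $w_t$ is a divisor on the normalized blow-up of a monomial ideal, so it is a monomial valuation.

If both $a$ and $e$ divided the generator of $\mathfrak qO$, then $w_t(a),w_t(e)\le1$, and $w_t(I)$ would be bounded. So we may assume $\mathfrak qO=a^\mu O$. Then $I\subset eO$, and $w_t=\nu_{s_t}$ with $s_t\to\infty$. Since $\nu_s(f)$ is nondecreasing in $s$ for $f\in R$, (5) follows from (6).

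**Step 2: an $H$-stable local subring of $O$.** We may replace $(O,e)$ by $(O_n,e/a^n)$, where
$$O_n=O[e/a^n]_{(a,\,e/a^n)}.$$
This only shifts the parameter $s$, and it changes neither $O_{(e)}$ nor $O/eO$.

Every element of $O\setminus eO$ is a unit times a fixed power of $a$ in $O_n$ for all large $n$. Consequently, every element of $O+eO_{(e)}$ lies in $O_n$ for all large $n$.

Put $P=eO\cap R$. Since $P\supset I_H$, the group $H$ preserves $P$ and acts trivially on $\kappa(P)$. By (F1),
$$V=(O/eO)\cap\kappa(P)$$
is a DVR essentially of finite type over $R/P$.

Choose finitely many elements of $R_P$ whose residues lie in $V$ and generate it over $R/P$ up to localization. Adjoin them and their $H$-conjugates to $R$, and normalize. The resulting ring $B_1\subset R_P$ is $H$-stable and of finite type over $R$, and its image in $\kappa(P)$ lies in $V$. So after replacing $O$ by some $O_n$, we have $B_1\subset O$.

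Let $B$ be the localization of $B_1$ at the preimage of $\mathfrak m_V$. Then $B$ is an $H$-stable excellent normal local domain dominated by $O$. The prime $\mathfrak p=eO\cap B$ is $H$-stable, and $B/\mathfrak p=V$.

**Step 3: comparison of jets.** Choose $\tau\in\mathfrak q$ generating $\mathfrak qO$. We claim that for every $N$ there are integers $N'$ and $c$ such that
$$B\cap(\tau^{k+c},e^{N'})O\ \subset\ \tau^kB+\mathfrak p^{(N)}\qquad\text{for all }k\ge0,\tag{7}$$
where $\mathfrak p^{(N)}$ is the symbolic power.

The completion $\hat B$ is a normal domain, and $\hat{\mathfrak p}=\mathfrak p\hat B$ is prime with quotient $\hat V$. Let $O'$ be the localization of $O\otimes_B\hat B$ at the maximal ideal generated by $a,e$. By flatness, $O'$ is regular with parameters $a,e$. It is birational and essentially of finite type over $\hat B$.

The prime $eO'\cap\hat B$ contains $\hat{\mathfrak p}$ but not $\tau$, so it equals $\hat{\mathfrak p}$. By (F3), applied to $\hat B_{\hat{\mathfrak p}}$, there is $N'$ with
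$$J:=e^{N'}O'\cap\hat B\ \subset\ \hat{\mathfrak p}^{(N)}=\mathfrak p^{(N)}\hat B .$$
Consider $M=\hat B/J\subset M'=O'/e^{N'}O'$ and its saturation
$$M^{\rm sat}=\{x\in M':\tau^nx\in M\text{ for some }n\}.$$

Filter $M^{\rm sat}$ by its intersections with the $e^iM'$. The graded pieces are $\hat V$-submodules of the DVR $O'/eO'$. They have finite rank, because $M^{\rm sat}[1/\tau]=M[1/\tau]$ has finite length over $\hat B[1/\tau]$. Each piece thus lies in the unit ball of a finite-dimensional normed space over the complete field $\operatorname{Frac}\hat V$. By equivalence of norms, each piece is finitely generated.

It follows that $\tau^cM^{\rm sat}\subset M$ for some $c$. If $f$ belongs to the left side of (7), its class in $M'$ lies in $\tau^{k+c}M^{\rm sat}\subset\tau^kM$. So $f\in(\tau^kB+\mathfrak p^{(N)})\hat B$, and faithful flatness gives (7).

Now fix $s_0$ with $\nu_{s_0}\in U$, and fix $h\in H$. Suppose that $f\in R$ satisfies $\nu_{s_0}(hf)\ge k+c+N's_0$. Then $hf\in(\tau^{k+c},e^{N'})O$. Applying (7) and then $h^{-1}$ gives
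$$f\in(h^{-1}\tau)^kB+\mathfrak p^{(N)}.$$
We have $\mathfrak p^{(N)}\subset e^NO$ and $h^{-1}\tau\equiv\tau \pmod{eO}$. So $\nu_s(f)\ge\min\{k,Ns\}$ for $s\ge1$. We have shown that for every $N$ there is a constant $C_N$ with
$$\nu_s(f)\ge\min\{\nu_{s_0}(hf)-C_N,\ Ns\}\qquad(f\in R,\ s\ge1).\tag{8}$$

**Step 4: conclusion.** Suppose that $\beta:=\sigma(\nu_{s_0}\circ h)>\alpha$. Choose $\varepsilon>0$ with $\alpha+2\varepsilon<\beta$. Take $z,F,C$ as in Proposition 3.2, and an integer $L$ with $C/L<\varepsilon$. There is $C'>0$ with $\nu_s(F'(z))\le C's$ for all $s\ge1$.

For large $m$, put $s=\varepsilon m/(LC')$. By (1) and (5),
$$\nu_s(\mathfrak a_m)\le m(\alpha+2\varepsilon)+C.$$
Fix $N\ge\beta LC'/\varepsilon$, independently of $m$. Every $f\in\mathfrak a_m$ satisfies $\nu_{s_0}(hf)\ge m\beta$. So (8) gives
$$\nu_s(\mathfrak a_m)\ge m\beta-C_N.$$
These two inequalities are incompatible as $m\to\infty$. Hence $y=\nu_{s_0}$ has the required property. ∎

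## 5. Proof of Theorem C

### 5.1. The Galois case

Keep the setting of §4. We first find primitive elements adapted to a given point.

**Lemma 5.1.** *Let $y_0\in\mathcal V$ and $H=H(y_0)$. The maximal ideal of $R^H$ contains a primitive element $z$ for $\operatorname{Frac}R^H/\operatorname{Frac}\Lambda$ whose minimal polynomial $F$ satisfies $y_0(F'(z))<\infty$.*

*Proof.* Let $P=\{x:y_0(x)=\infty\}$, a nonmaximal prime. Suppose that $g\in G$ satisfies $gz\equiv z \pmod P$ for all $z\in R^H$. For $x\in R$, the polynomial $\prod_{h\in H}(T-hx)$ has coefficients in $R^H$ and is congruent to $(T-x)^{|H|}$. Its $g$-conjugate has the root $gx$. So $(gx-x)^{|H|}\in P$, and therefore $g\in H$.

Thus, for each $g\notin H$, the $\Lambda$-linear map $R^H\to R/P$ given by $z\mapsto gz-z$ is nonzero. The domain $\Lambda/(P\cap\Lambda)$ is not a field, so it is infinite. Hence some $z$ lies outside all these kernels. Multiply it by an element of $\mathfrak m_\Lambda\setminus P$. Then $z$ has stabilizer $H$, and
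$$F'(z)=\prod_{gH\ne H}(z-gz)\notin P.\qquad∎$$

For $j\geq1$, let $\mathfrak d_j$ be the product of the ideals $I_{H'}$ over all subgroups $H'$ of order greater than $j$. It is $G$-stable, and
$$\mathcal V_j:=\{y:|H(y)|\le j\}=\{y:y(\mathfrak d_j)<\infty\}$$
is open. We prove by induction on $j$ that $\sigma$ is continuous on $\mathcal V_j$. The case $j=1$ follows from Lemma 5.1 and Proposition 3.2.

Let $j\ge2$, and write $\rho(y)=y(\mathfrak d_j)$. Suppose that $\sigma>\sigma_*$ somewhere on $\mathcal V_j$. For a small rational $\eta>0$, the upper semicontinuous function $\sigma-\sigma_*-\eta\rho$ has a positive maximum
$$\gamma=\sigma(y_0)-\sigma_*(y_0)-\eta\rho(y_0)>0.\tag{9}$$
By induction, $H=H(y_0)$ has order exactly $j$. Fix $0<\delta<\gamma/(4j)$. We will use Lemma 2.2 to contradict (9).

**Step 1: averaging.** By compactness, there is $k$ with
$$u_k<\sigma_*+\eta\rho+\gamma+\delta\quad\text{on }\mathcal V.\tag{10}$$
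Put $M=1+\sup\sigma$. Choose an integer $t>1$ larger than $M/\eta$, than $\max_{\mathcal V}y(\mathfrak a_k)$, and than every $v_i(I_H)$. The set
$$\Sigma=\{y\in\mathcal V:\ t\le y(I_H)\le t+1,\ \ \eta\rho(y)\le M\}$$
is a compact subset of $\mathcal T_H$.

We claim that $\Sigma\subset\mathcal V_{j-1}$. Let $y\in\Sigma$. If there were $g\in H(y)\setminus H$, then $\rho(y)\ge y(I_{\langle H,g\rangle})\ge t>M/\eta$, which is impossible. So $H(y)\subset H$. The inclusion is strict because $y(I_H)<\infty$.

On $\mathcal T_H$, define
$$\bar\sigma(y)=\frac1j\sum_{h\in H}\sigma(y\circ h).$$
For $y\in\Sigma$, (4) gives $u_k(y\circ h)=u_k(y)\ge\sigma(y)$. So (10) gives
$$\sigma(y\circ h)\ge\sigma(y)-\eta\rho(y)-\gamma-\delta .$$
Using this only for the $j-1$ elements $h\ne1$, we get
$$\bar\sigma\ \ge\ \sigma-\eta\rho-\Big(1-\frac1j\Big)\gamma-\delta\quad\text{on }\Sigma.\tag{11}$$

**Step 2: a filtration on $R^H$.** By induction, $\bar\sigma$ is continuous on the $H$-stable open set $\mathcal T_H\cap\mathcal V_{j-1}$. Multiply it by a continuous cutoff function with values in $[0,1]$, equal to $1$ on $\Sigma$ and compactly supported in this open set. Approximating the product from below by Lemma 2.1, we obtain a PL function $\theta$ with
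$$\theta\le\bar\sigma\ \text{ on }\mathcal T_H,\qquad\theta\le0\ \text{ off }\mathcal T_H,\qquad\theta\ge\bar\sigma-\delta\ \text{ on }\Sigma.$$
Fix a model on which $\theta$ is determined, and put
$$\mathfrak a'_n=\{f\in R^H:\ w(f)\ge n\bar\sigma(w)\text{ for every vertex }w\in\mathcal T_H\}.$$
By Lemma 2.1(1),
$$y(\mathfrak a_n')\ge n\theta(y)\quad\text{on }\mathcal V.\tag{12}$$

For $y\in\mathcal T_H$, put $\sigma'(y)=\inf_ny(\mathfrak a'_n)/n$. This function has two properties.

*It is continuous at $y_0$.* Put $\mathfrak q'=\mathfrak q\cap R^H$. Taking norms shows that $1\le y(\mathfrak q')\le j$ on $\mathcal T_H$. By (F1), the data $(R^H,\mathfrak a'_\bullet,\mathfrak q')$ are of the kind considered in Theorem C. Restriction followed by division by $y(\mathfrak q')$ maps $\mathcal T_H$ continuously to the corresponding space of semivaluations. Now apply Proposition 3.2 to $R^H$, with the element $z$ of Lemma 5.1.

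*It satisfies $\sigma'\le\bar\sigma$.* The ideal $\mathfrak b=\prod_{h\in H}h(\mathfrak a_n)$ is $H$-stable, and $\mathfrak b^i\cap R^H\subset\mathfrak a'_{ijn}$. By (F2),
$$\sigma'(y)\le \frac{y(\mathfrak b)}{jn}=\frac1j\sum_hu_n(y\circ h).$$
Let $n\to\infty$.

By Proposition 4.1, every neighborhood of $y_0$ contains a point where $\bar\sigma\le\sigma_*(y_0)$. The two properties therefore give $\sigma'(y_0)\le\sigma_*(y_0)$. Choose $n$ and $f_0\in\mathfrak a'_n$ with
$$y_0(f_0)/n\le\sigma_*(y_0)+\delta.$$

**Step 3: the contradiction.** Choose $x\in\mathfrak d_j$ with $y_0(x)=\rho(y_0)$, and $\tau\in\mathfrak q$ with $y_0(\tau)=1$. Choose a rational number $\kappa$ with
$$2\delta<\kappa-(1-1/j)\gamma<3\delta.$$
The function
$$\psi(y)=y(f_0)/n+\eta\,y(x)+\kappa\,y(\tau)$$
has the form $y(f)/m$ for some $f\in R$ and $m\ge1$.

On $\Sigma$, (11) and (12) give
$$\psi\ge\bar\sigma-\delta+\eta\rho+\kappa>\sigma.$$
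On the rest of the shell $\{t\le y(I_H)\le t+1\}$, we have $\psi\ge\eta\rho>M>\sigma$. Since $y_0(I_H)=\infty$, Lemma 2.2 and (9) give
$$\sigma(y_0)\le\psi(y_0)<\sigma_*(y_0)+\eta\rho(y_0)+\Big(1-\frac1j\Big)\gamma+4\delta=\sigma(y_0)-\frac\gamma j+4\delta .$$
This contradicts the choice of $\delta$. The induction is complete, and taking $j=|G|$ proves the Galois case.

### 5.2. Complete local rings

Let $R$ be a complete normal local domain. It is finite over a complete regular local subring $\Lambda$, with separable extension of fraction fields. This is Cohen's theorem, or the Cohen–Gabber theorem in characteristic $p$ [KS].

Let $\tilde R$ be the integral closure of $R$ in a Galois closure over $\operatorname{Frac}\Lambda$. Then $R=\tilde R^H$ for a finite group $H$, say of order $d$. Define $\tilde{\mathfrak a}_k\subset\tilde R$ using all extensions of the $v_i$, with the same constants $c_i$. These ideals are $H$-stable, and $\tilde{\mathfrak a}_k\cap R=\mathfrak a_k$.

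Given $\delta$, choose $k$ by §5.1 for $(\tilde R,\tilde{\mathfrak a}_\bullet,\mathfrak q\tilde R)$. Every $y\in\mathcal V$ extends to a semivaluation $\tilde y$ on $\tilde R$. By (F2), there is $i\le d$ with $u_{ik}(y)\le\tilde y(\tilde{\mathfrak a}_k)/k$. Hence, for all $l$,
$$u_{d!k}(y)\le\frac{\tilde y(\tilde{\mathfrak a}_k)}k\le\frac{\tilde y(\tilde{\mathfrak a}_l)}l+\delta\le u_l(y)+\delta .$$
This proves Theorem C for $R$.

### 5.3. The general case

Fix $y_0\in\mathcal V$ and a rational $\delta>0$. Let $\mathfrak n=\{x:y_0(x)>0\}$, and let $\hat R$ be the completion of $R_{\mathfrak n}$. By excellence, $\hat R$ is a normal domain and $R\to\hat R$ is a regular morphism.

Let $V_i$ be the valuation ring of $v_i$, with uniformizer $a_i$. The ring $V_i\otimes_R\hat R$ is a regular domain, birational and essentially of finite type over $\hat R$. In it, $a_i$ generates a radical ideal, possibly the unit ideal. By flatness, the filtration $\mathfrak a_k\hat R$ is defined by the divisorial valuations attached to the minimal primes of these ideals. These valuations are positive on $\mathfrak q\hat R$.

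By §5.2 and the valuative criterion for integral dependence, there is $k$ with $\delta k\in\mathbf Z$ such that
$$\mathfrak q^{\delta kl}\,\mathfrak a_{kl}\hat R\ \subset\ \overline{\mathfrak a_k^l\hat R}\qquad\text{for all }l.$$
Integral dependence descends under faithfully flat maps, so the same containments hold in $R_{\mathfrak n}$. Thus $\sigma(w)\ge u_k(w)-\delta$ for every $w\in\mathcal V$ whose center on $R$ is contained in $\mathfrak n$.

Fix a model on which $u_k$ is determined. Choose $x\in R\setminus\mathfrak n$ such that $w(x)\ge u_k(w)$ for each of the finitely many vertices $w$ whose center is not contained in $\mathfrak n$. For $f\in\mathfrak a_n$, we then have $w(fx^n)\ge n(u_k(w)-\delta)$ at every vertex. Lemma 2.1(1) gives
$$\sigma(y)\ge u_k(y)-\delta-y(x)\quad\text{on }\mathcal V.$$
Since $y_0(x)=0$, it follows that $\sigma_*(y_0)\ge u_k(y_0)-\delta\ge\sigma(y_0)-\delta$. As $y_0$ and $\delta$ were arbitrary, $\sigma$ is continuous. This proves Theorem C. ∎

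## 6. Base loci

**Proof of Theorem A.** If $m$ works, so does every multiple of $m$. Choose an ample $\mathbf Q$-divisor $A_0$ with $A-A_0$ ample, and put $D'=D+A-A_0$. Then $v(\|D'\|)\le v_{\rm num}(D)$. So it suffices to find $m$ with
$$v(\mathfrak b|m(D'+A_0)|)\le m\,v(\|D'\|)\quad\text{for all }v.$$
By quasi-compactness and scaling, we may assume that $S$ is affine and $D'$ is Cartier.

Choose a very ample Cartier divisor $M$ with $M-D'$ globally generated, and a rational $\varepsilon>0$ with $A_0-\varepsilon M$ ample. Since a multiple of $A_0-\varepsilon M$ is globally generated, we may replace $A_0$ by $\varepsilon M$.

Finitely many members of $|M-D'|$ have empty intersection. So it suffices to fix $E\in|M-D'|$ and to treat the valuations whose center lies outside $E$. We may assume that $\beta:=v(\|D'\|)$ is finite.

Consider
$$R=\bigoplus_{d\ge0}H^0(X,dM),\qquad\mathfrak a_k=\bigoplus_{d\ge0}H^0(X,dM-kE),\qquad\mathfrak q=\mathfrak a_1 .$$
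The ring $R$ is an excellent normal domain. The filtration is defined by the divisorial valuations $\sum f_d\mapsto\min_d\operatorname{ord}_{E_i}(f_d)$, where the $E_i$ are the components of $E$.

Choose $d_0\geq1$ with $d_0M-E$ globally generated. Take $k$ from Theorem C for $\delta=\varepsilon/d_0$. Let $f_1,\dots,f_p$ be nonzero homogeneous generators of $\mathfrak a_k$, of degrees $d_1,\dots,d_p$. None of these choices depends on $v$.

For $\lambda>0$, define a valuation on $R$ by
$$y_\lambda\Big(\sum_d g_d\Big)=\min_d\{v(g_d)+\lambda d\},$$
where $v$ is evaluated in a trivialization at its center. Since $c(v)\notin E$, we have
$$y_\lambda(\mathfrak q)\le\lambda d_0,\qquad y_\lambda(\mathfrak a_l)\le v(\mathfrak b|lD'|)+\lambda l.$$
Theorem C therefore gives
$$\min_i\{v(f_i)+\lambda d_i\}\le k\beta+\lambda k(1+\varepsilon)\qquad\text{for all }\lambda>0 .$$
By separation of convex sets in the plane,
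$$\big(k(1+\varepsilon),\,k\beta\big)\in\operatorname{conv}\{(d_i,v(f_i))\}_i+\mathbf R_{\ge0}^2 .$$
Equivalently, $\sum t_iv(f_i)\le k\beta$ at some point of the rational polytope
$$\Pi=\Big\{t\in\mathbf R^p_{\ge0}:\ \sum t_i=1,\ \sum t_id_i\le k(1+\varepsilon)\Big\}.$$
The same inequality then holds at some vertex $t$ of $\Pi$.

The polytope $\Pi$ does not depend on $v$. Let $N$ be a common denominator for $\varepsilon$ and all vertices of $\Pi$, and put $m=Nk$. The product $\prod f_i^{Nt_i}$ is a section of $dM-mE$ with $d\le m(1+\varepsilon)$, and its value under $v$ is at most $m\beta$. Multiply it by a section of $(m(1+\varepsilon)-d)M$ that does not vanish at $c(v)$. We obtain a section of
$$m(1+\varepsilon)M-mE\ \sim\ m(D'+\varepsilon M)$$
whose value is at most $m\beta$. ∎

**Proof of Theorem B.** If $c(v)\notin\mathbf B_-(D)$, then $v(\|D+A\|)=0$ for every $A$, so $v_{\rm num}(D)=0$. Conversely, if $v_{\rm num}(D)=0$, then Theorem A shows that $c(v)\notin\mathbf B(D+A)$ for every $A$. This proves the equivalence. Since each $\mathbf B(D+A)$ is closed, it also gives $\operatorname{NNef}(D)\subset\mathbf B_-(D)$ for pseudoeffective $D$.

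If $D$ is pseudoeffective, no point of $\mathbf B_-(D)$ is the generic point of $X$. Each such point is therefore the center of a divisorial valuation, and the reverse inclusion follows. If $D$ is not pseudoeffective, both loci are $X$. ∎

**Proof of Corollary D.** Let $\pi$ be a uniformizer, and normalize the points of $X_K^{\rm an}$ by $y(\pi)=1$. Fix an ample Cartier divisor $M$ on $X$. Since $D$ is ample on $X_K$, there are positive integers $n,c$ with $\pi^c\in\mathfrak b|nD-M|$.

Let $\varepsilon>0$ be rational, and take a sufficiently divisible $m$ as in Theorem A for $A=\varepsilon M$. By the valuative criterion, $(\mathfrak b|lD|)^m$ is integral over $(\mathfrak b|m(D+\varepsilon M)|)^l$ for every $l$. Put $m'=m(1+n\varepsilon)$. Then
$$\pi^{cm\varepsilon}\,\mathfrak b|m(D+\varepsilon M)|\subset\mathfrak b|m'D|.$$
Hence, on all of $X_K^{\rm an}$,
$$\inf_l\frac{y(\mathfrak b|lD|)}l\ \le\ \frac{y(\mathfrak b|m'D|)}{m'}\ \le\ \inf_l\frac{y(\mathfrak b|lD|)}l+c\varepsilon .$$
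The infimum is finite because $D$ is ample on $X_K$. It is a uniform limit of continuous functions, so it is continuous. ∎
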